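\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\ti}{\tilde}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

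\title{Properness for cycles in non-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that compactness of the spaces of cycles of fixed homology class does not force a smooth complete variety to be projective. Every smooth projective variety of dimension at least four has a non-projective modification for which all of these spaces, and all moduli stacks of stable maps, are proper. In dimension three no such modification exists. The construction uses Hironaka's gluing of blow-ups, a variation of geometric invariant theory quotient, and a lower bound for the energy of curves in a flat projective bundle, which we deduce from the spectral gap theorem of Bourgain-Gamburd.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The volume of an effective cycle in a compact K\"ahler manifold $X$ depends only on its homology class. As shown by Lieberman \cite{lieb} and Fujiki \cite{fuj}, using a theorem of Bishop \cite{bish}, it follows that the space $\cC_\beta(X)$ of effective cycles of class $\beta \in H_{2p}(X,\Z)$ is compact. The same fact supplies the area bound in Gromov's compactness theorem \cite{gro}. For projective $X$ it underlies the properness of the stack $\Mbar_{g,m}(X,\beta)$ of stable maps \cite{fp}, and so the definition of Gromov-Witten invariants.

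Suppose now that $X$ is only a smooth complete complex variety, or more generally a {\em Moishezon manifold}, that is, a compact complex manifold bimeromorphic to a projective one. Such a manifold is K\"ahler only if it is projective \cite{moi}. Each irreducible component of $\cC_\beta(X)$ is still compact \cite{fuj}, but there may be infinitely many of them. For example, the threefolds of Hironaka \cite{hir}, \cite[Appendix B]{har:ag} contain a non-zero effective one-cycle that is homologous to zero, and all of its multiples lie in $\cC_0(X)$.

The known projectivity criteria say that a degenerate form of Hironaka's phenomenon is always present. For varieties this goes back to Kleiman \cite{kl:amp}. Peternell \cite{pet} showed that a non-projective Moishezon threefold carries a curve and a closed positive current whose sum is homologous to zero. Villalobos-Paz \cite{vp} showed that a non-projective Moishezon manifold of any dimension contains a rational curve whose negative lies in the closed cone of curves. These results exclude a bound for the volume of a one-cycle that is linear in its class. They do not exclude a non-linear bound, and so they leave open the converse of the compactness theorem:
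\begin{quote}
If all the spaces $\cC_\beta(X)$ of a Moishezon manifold $X$ are compact, must $X$ be projective?
\end{quote}
We know of no earlier counterexample, even if one asks only for compactness of the spaces of one-cycles.

The question turns on how well a limit of curve classes can be approximated by actual curves. If $\gamma$ is a pseudoeffective class on a smooth projective surface, then by Riemann-Roch its multiples stay within bounded distance of the classes of effective integral cycles; see Nakayama \cite[Chapter V]{nak} for divisors in general. This holds even in the example of Mumford \cite[I.10]{har:amp}, a flat $\P^1$-bundle over a curve, where no multiple of $\gamma$ is effective. We show that flat bundles of higher rank behave differently. A curve $\Gamma$ in a flat unitary $\P^r$-bundle has a degree $d(\Gamma)$ over the base and an {\em energy} $\cE(\Gamma)$, the integral of the fiberwise Fubini-Study form. If $r \ge 2$ and the holonomy has a spectral gap, then
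\begin{equation} \label{introenergy}
\cE(\Gamma) \ge c \, d(\Gamma)^{1 - 1/r}
\end{equation}
for some $c > 0$. The energy therefore bounds the degree, although it is the pairing with a class that is not ample. After division by $d(\Gamma)$, the inequality has the shape of the higher-dimensional Lehmer problem of Amoroso-David \cite{ad}.

Our main result answers the question for modifications of projective varieties, in every dimension. Volumes are taken with respect to any Hermitian metric, and $\Vert \cdot \Vert$ is any norm on $H_*(X,\R)$.

\begin{theorem} \label{main}
Let $X_0$ be a smooth complex projective variety of dimension $n$.
\begin{enumerate}
\item Suppose that $n \le 3$, and let $X \to X_0$ be a bimeromorphic morphism from a compact complex manifold. If $\cC_\beta(X)$ is compact for every $\beta \in H_2(X,\Z)$, then $X$ is projective.
\item Suppose that $n \ge 4$. There is a smooth complete non-projective variety $X$ with a morphism $X \to X_0$ that is an isomorphism outside a curve in $X_0$, and a constant $C$, such that every effective $p$-cycle $Z$ on $X$ satisfies
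$$ \vol(Z) \le \begin{cases} C \, \Vert [Z] \Vert^{(n-2)/(n-3)} & p = 1, \\ C \, \Vert [Z] \Vert & p \neq 1. \end{cases} $$
All the spaces $\cC_\beta(X)$ are compact, and all the stacks $\Mbar_{g,m}(X,\beta)$ are proper Deligne-Mumford stacks.
\end{enumerate}
\end{theorem}

\noindent Part (1) is proved in Section \ref{threefolds}, for every Moishezon threefold with a nef and big line bundle. There are Moishezon manifolds without such a bundle, see Jia-Meng \cite{jm}, and we do not decide the question for threefolds of that kind. Part (2) is proved by building $X$ so that the only obstruction to projectivity passes through a flat bundle satisfying \eqref{introenergy}. No symplectic form tames the complex structure of this $X$, see Remark \ref{sharp}. Nevertheless its Gromov-Witten invariants are defined in every genus and class, by integration against the virtual classes of Behrend-Fantechi \cite{bf}.

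\section{Cycles and stable maps}

In this section we relate bounds on cycles to projectivity and to properness. Let $X$ be a compact complex manifold with Hermitian form $\omega$. The volume of an effective $p$-cycle is $\vol(Z) = \int_Z \omega^p$. The letters $c$ and $C$ denote positive constants that are independent of the cycle and may change from line to line.

Integration of closed forms and Lelong's inequality give
\begin{equation} \label{basic}\Vert [Z] \Vert \le C \vol(Z), \qquad \mult_x Z \le C \vol(Z) \quad \forall x \in X .
\end{equation}
If $\nu: T \to X$ is a morphism from a projective scheme with ample divisor $A$, then $\nu^* \omega$ is bounded by a multiple of a Fubini-Study form. Hence for effective $p$-cycles $Z$ on $T$
\begin{equation} \label{push}
\vol(\nu_* Z) \le C \, A^p \cdot Z .
\end{equation}
The space $\cC_\beta(X)$ is compact if and only if the volume is bounded on it \cite{lieb,fuj}.

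\subsection{Linear bounds}

Denote by $\cK(X) \subset H_2(X,\R)$ the closure of the set of classes $[\Gamma]/\vol(\Gamma)$, where $\Gamma$ runs over the irreducible curves in $X$. It is compact by \eqref{basic}. The following is a form of Seshadri's criterion.

\begin{lemma} \label{linear}
A Moishezon manifold $X$ is projective if and only if the convex hull of $\cK(X)$ does not contain $0$.
\end{lemma}

\begin{proof}
An ample class is positive on $\cK(X)$ by \eqref{push}. Conversely, suppose that some linear form is positive on $\cK(X)$.

Let $\nu: \ti X \to X$ be a modification with $\ti X$ smooth and projective \cite{moi}. If a rational combination $\alpha$ of curve classes is orthogonal to all divisors on $X$, then $\nu^* \alpha$ is a Hodge class orthogonal to all divisors on $\ti X$. It vanishes by the hard Lefschetz and Hodge index theorems, and so does $\alpha = \nu_* \nu^* \alpha$. Our linear form therefore agrees on $\cK(X)$ with a real divisor class. Perturbing and rescaling, we find a line bundle $R$ and $\epsilon > 0$ such that
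$$ R \cdot \Gamma \ge c \vol(\Gamma) \ge \epsilon \mult_x \Gamma $$
for all curves $\Gamma$ and points $x$.

Let $T \subset X$ be a subvariety of dimension $p > 0$. Take a projective resolution of $T$ and blow up a general point, with exceptional divisor $E$. Then $R - \epsilon E$ is nef, so $R^p \cdot T \ge \epsilon^p$. The Nakai-Moishezon criterion, which holds for Moishezon spaces \cite{moi}, \cite[Theorem 3.11]{kol}, shows that $R$ is ample.
\end{proof}

\subsection{Degrees}

On a variety it is convenient to replace the volume by an algebraic quantity.

\begin{definition} \label{degree} {\rm (Degree of a cycle)}
Let $X$ be a smooth complete variety. A {\em Chow cover} of $X$ consists of a finite partition into locally closed subschemes $X^i$, projective schemes $T_i$ with ample divisors $A_i$, and morphisms $T_i \to X$ under which the inverse image of $X^i$ maps isomorphically onto $X^i$. A subvariety $Z$ of dimension $p$ with generic point in $X^i$ has a birational lift $\ti Z \subset T_i$. Its {\em degree} is $\deg(Z) = A_i^p \cdot \ti Z$. The degree is extended linearly to cycles.
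\end{definition}

\noindent By \eqref{basic} and \eqref{push}, every effective cycle satisfies
\begin{equation} \label{compare}
\Vert [Z] \Vert \le C \vol(Z) \le C \deg(Z) .
\end{equation}

\begin{proposition} \label{proper}
Suppose that the effective one-cycles of class $\beta$ on a smooth complete variety $X$ have bounded degree for some Chow cover. Then $\Mbar_{g,m}(X,\beta)$ is a proper Deligne-Mumford stack for all $g$ and $m$.
\end{proposition}

\begin{proof}
The stack is open in the stack of maps from prestable curves to $X$. It is therefore algebraic and locally of finite type \cite{ols}, and it is Deligne-Mumford since automorphism groups are finite.

A stable map of class $\beta$ has a bounded number of non-constant components. By stability its dual graph belongs to a finite set. The normalization of each component lifts to a map of bounded genus and degree to one of the $T_i$. Marked smooth curves with such maps form stacks of finite type, and the matching at the nodes is a closed condition. Hence $\Mbar_{g,m}(X,\beta)$ is of finite type.

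It remains to check the valuative criteria. Consider a stable map over the fraction field of a complete discrete valuation ring $R$. The closure $T$ of its image in $X_R$ is proper over $R$ with fibers of dimension at most one. An ample line bundle on the closed fiber lifts to $T$, so $T$ embeds in a projective space over $R$. Every extension of the map, also after base change, factors through $T$. Existence and uniqueness of the stable limit now follow from the case of a projective space \cite[Section 4.2]{fp}.
\end{proof}

\section{Projectivity for threefolds} \label{threefolds}

In this section we prove Theorem \ref{main} (1). Moishezon manifolds of dimension at most two are projective, and the pull-back of an ample bundle on $X_0$ is nef and big. So it suffices to prove the following.

\begin{theorem}
Let $X$ be a non-projective Moishezon threefold with a line bundle $N$ that is big and non-negative on every curve. Then $\cC_\beta(X)$ is non-compact for some $\beta \in H_2(X,\Z)$.
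\end{theorem}

\begin{proof}
Let $\nu: \ti X \to X$ be a modification with $\ti X$ smooth and projective. Write $\nu^* N$ as the sum of an ample and an effective $\Q$-divisor. By \eqref{push} there is a proper closed analytic subset $\Theta \subset X$ such that $N \cdot \Gamma \ge c \vol(\Gamma)$ for all irreducible curves $\Gamma \not\subset \Theta$. By Lemma \ref{linear} there is a finite relation
$$ \sum_i t_i \kappa_i = 0, \qquad t_i > 0, \quad \kappa_i \in \cK(X) . $$
Since $N$ is non-negative on $\cK(X)$, it vanishes on each $\kappa_i$. So each $\kappa = \kappa_i$ is a limit of classes $[\Gamma_j]/\vol(\Gamma_j)$ with $\Gamma_j \subset \Theta$.

We claim that there are effective one-cycles $Z_\kappa(s)$, $s > 0$, with
\begin{equation} \label{approx}
[Z_\kappa(s)] = s \kappa + O(1), \qquad \lim_{s \to \infty} \vol(Z_\kappa(s)) = \infty .
\end{equation}
If some curve occurs infinitely often among the $\Gamma_j$, take suitable multiples of it. Otherwise we may assume that the $\Gamma_j$ are distinct and lie in one irreducible surface $T \subset \Theta$. The map $\nu$ is an isomorphism over the generic point of $T$. Let $\ti T$ be a resolution of the strict transform of $T$, with ample divisor $A$ and induced map $\tau: \ti T \to X$. After passing to a subsequence, the lifts $\ti \Gamma_j \subset \ti T$ satisfy
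$$ [\ti \Gamma_j]/(A \cdot \ti \Gamma_j) \to \eta \neq 0, \qquad \vol(\Gamma_j)/(A \cdot \ti \Gamma_j) \to a \ge 0 . $$
The class $\eta$ is nef because the curves are distinct, and $\tau_* \eta = a \kappa$.

Let $R$ be the image in $X$ of a general very ample divisor on $\ti X$. Then $\nu^* R$ is the sum of that divisor and an effective exceptional one, so $\tau^* R$ is big. A big class is positive on a non-zero nef class. Hence $R \cdot \tau_* \eta > 0$, which gives $a > 0$ and $\kappa \neq 0$.

Choose integral divisor classes $\eta_s$ at bounded distance from $(s/a) \eta$, and put $\Delta_s = \eta_s + 2lA$. For a large integer $l$ independent of $s$, both $\Delta_s - lA$ and $\Delta_s - K_{\ti T} - lA$ are nef. By Kodaira vanishing and Riemann-Roch,
$$ h^0(\Delta_s) = \chi(\cO_{\ti T}) + \tfrac12 \Delta_s \cdot (\Delta_s - K_{\ti T}) \ge \chi(\cO_{\ti T}) + \tfrac12 l^2 A^2 > 0 . $$
Let $Z_\kappa(s)$ be the push-forward of a member of $|\Delta_s|$. Its class is $s\kappa + O(1)$, and its volume tends to infinity by \eqref{basic}. This proves \eqref{approx}.

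The cycles $\sum_i Z_{\kappa_i}(s t_i)$ have bounded classes, and their volumes tend to infinity. A bounded subset of $H_2(X,\R)$ has finite inverse image in $H_2(X,\Z)$, so the volume is unbounded on some $\cC_\beta(X)$.
\end{proof}

\section{The energy inequality} \label{energysec}

In this section we prove \eqref{introenergy}. Fix $r \ge 2$. The input from harmonic analysis is the following.

\begin{theorem} {\rm (Bourgain-Gamburd \cite{bg})}
Let $\Sigma \subset SU(r+1)$ be a finite set of matrices with algebraic entries that generates a dense subgroup. Then the operator of averaging over $\Sigma \cup \Sigma^{-1}$ has a spectral gap on $L^2(SU(r+1))$.
\end{theorem}

\noindent Fix such a set $\Sigma$, and give $\P^r$ its invariant probability measure. We use the theorem in the form
\begin{equation} \label{gap}
\Vert v - \bar v \Vert_2^2 \le C \sum_{a \in \Sigma} \Vert v \circ a - v \Vert_2^2 \qquad \forall v \in L^2(\P^r),
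\end{equation}
where $\bar v$ is the mean of $v$.

Let $B$ be a smooth projective curve of genus $g_B \ge \max(2, \# \Sigma)$. Its fundamental group surjects onto a free group of rank $g_B$, so there is a homomorphism
$$ \rho: \pi_1(B) \to SU(r+1) $$
whose image contains $\Sigma$. Denote by $V \to B$ the associated flat vector bundle and by $Y = \P(V)$ the bundle of lines in $V$. Let $f$ be the class of a fiber and $\xi = c_1(\cO_Y(1))$. The Fubini-Study forms in flat trivializations patch to a form representing $\xi$. This form is semipositive with one-dimensional kernel. In particular
$$ \xi^{r+1} = 0, \qquad \xi^r \cdot f = 1, $$
and $\xi + f$ is ample. For an effective one-cycle $\Gamma$ on $Y$ put
$$ \cE(\Gamma) = \xi \cdot \Gamma, \qquad d(\Gamma) = f \cdot \Gamma . $$

Give $B$ a K\"ahler metric of area one and $Y$ the probability measure that is locally the product. For a function $u$ on $Y$, let $\nabla u$ denote its derivative along $B$ in a flat trivialization.

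\begin{lemma} \label{poincare}
Let $u$ be a bounded real function on $Y$ that is locally Lipschitz outside finitely many fibers and vanishes on a set of measure at least $1/2$. Then
$$ \int_Y u^2 \le C \int_Y |\nabla u|^2, $$
with $C$ independent of $u$.
\end{lemma}

\begin{proof}
We may assume that $I = \int_Y |\nabla u|^2$ is finite. Lift $u$ to $\ti B \times \P^r$, where $\ti B$ is the universal cover. The functions $u_b = u(b, \cdot)$ satisfy $u_{\sigma b} \circ \rho(\sigma) = u_b$ for $\sigma \in \pi_1(B)$. Choose lifts $\sigma_a \in \pi_1(B)$ of the elements $a \in \Sigma$. Let $\Delta \subset \ti B$ be a relatively compact disk containing a fundamental domain $\Delta_0$ and its translates $\sigma_a \Delta_0$.

For almost every $y \in \P^r$ the function $u(\cdot, y)$ lies in $W^{1,2}(\Delta)$, since points have capacity zero. Let $v(y)$ be its mean over $\Delta$. The Poincar\'e inequality on $\Delta$, integrated over $y$, gives
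\begin{equation} \label{local}
\int_\Delta \Vert u_b - v \Vert_2^2 \, db \le C I .
\end{equation}
For $b \in \Delta_0$ we have
$$ \Vert v \circ a - v \Vert_2 \le \Vert v - u_{\sigma_a b} \Vert_2 + \Vert u_b - v \Vert_2 . $$
Square this, integrate over $\Delta_0$ and apply \eqref{gap} to obtain $\Vert v - \bar v \Vert_2^2 \le CI$. Together with \eqref{local} this gives $\int_Y (u - \bar v)^2 \le CI$. On the set where $u$ vanishes we find $\bar v^2 \le 2CI$, and the lemma follows.
\end{proof}

\begin{theorem} \label{energy}
There is a constant $c > 0$ such that $\cE(\Gamma) \ge c \, d(\Gamma)^{1 - 1/r}$ for every effective one-cycle $\Gamma$ on $Y$.
\end{theorem}

\begin{proof}
The right-hand side is subadditive, so we may assume that $\Gamma$ is irreducible and $d = d(\Gamma) \ge 1$. Away from finitely many points of $B$, the curve is locally the union of the graphs of holomorphic maps $q_1, \ldots, q_d$ to $\P^r$ in a flat trivialization. Since these maps are holomorphic,
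\begin{equation} \label{dirichlet}
\int_B \sum_{i=1}^d |dq_i|^2 \le C \, \cE(\Gamma) .
\end{equation}

Normalize the metric on $\P^r$ so that a ball of radius $s \le \pi/2$ has measure $\mu(s) = \sin^{2r} s$. Define $s$ by $d \, \mu(s) = 1/2$, so that $s^{-2} \le (2d)^{1/r}$. Put
$$ \chi_i(b,y) = \max \left( 0, \, 1 - \frac{\dist(y, q_i(b))}{s} \right), \qquad u = \Big( \sum_{i=1}^d \chi_i^2 \Big)^{1/2} . $$
The square root is the usual device for passing from almost invariant measures to almost invariant vectors in $L^2$. The function $u$ does not depend on the trivialization or on the ordering of the $q_i$. By the choice of $s$ it satisfies the hypotheses of Lemma \ref{poincare}.

On the ball of radius $s/2$ about $q_i(b)$ we have $\chi_i \ge 1/2$. On the other hand, by the Cauchy-Schwarz inequality $|\nabla u|^2 \le \sum_i |\nabla \chi_i|^2$ almost everywhere. Here $|\nabla \chi_i| \le s^{-1} |dq_i|$, and $\nabla \chi_i$ vanishes outside the ball of radius $s$. Lemma \ref{poincare} and \eqref{dirichlet} give
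$$ \tfrac14 \, d \, \mu(s/2) \le \int_Y u^2 \le C s^{-2} \mu(s) \, \cE(\Gamma) . $$
Since $\mu(s) \le 2^{2r} \mu(s/2)$, we conclude that $d \le C d^{1/r} \cE(\Gamma)$.
\end{proof}

\section{Construction}

In this section we construct a non-projective modification of $\P^n$ for $n = r + 2 \ge 4$. Over the complement of two points $o_+$ and $o_-$, it is the blow-up of two curves that meet only at these points. As in Hironaka's example, we complete it over $o_+$ and $o_-$ in ways that impose opposite inequalities on an ample divisor.

\subsection{The centers}

Let $L \subset \P^n$ be a line and $o_+, o_- \in L$ distinct points. Let $X_1 = \Bl_L \P^n$, with exceptional divisor $D$. The fiber $\Pi$ of $D$ over $o_+$ is isomorphic to $\P^r$, and $-D$ restricts to its hyperplane class.

Take for $B \subset \Pi$ a smooth plane curve whose degree $\delta$ is large enough for Section \ref{energysec} to apply, and let $V \to B$ be the flat bundle defined there. The normal bundle $\cN_B$ of $B$ in $X_1$ has rank $r+1$. Since $K_{X_1} \cdot B = - r \delta$, its degree is $r \delta + \delta(\delta - 3)$.

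Choose an integer $k > \delta$ such that $\cN_B^\vee \otimes V(k)$ is globally generated, and a general homomorphism
$$ \psi: \cN_B \to V(k) . $$
By Bertini's theorem $\det \psi$ has simple zeros. The restriction of $\psi$ to the rank $r$ subbundle $\cN_{B/D}$ is injective at every point, since failure of injectivity has codimension two. Denote by $\Lambda \subset B$ the zero set of $\det \psi$. For $b \in \Lambda$ the kernel of $\psi_b$ is a line transverse to $D$. Comparing degrees gives
\begin{equation} \label{count}
\# \Lambda - k \delta = r \delta (k-1) - \delta(\delta - 3) > 0 .
\end{equation}

\begin{lemma} \label{center}
There is a smooth irreducible curve $S \subset X_1$, with image $\bar S \subset \P^n$, that has the following properties.
\begin{enumerate}
\item The curve $S$ meets $D$ transversally, in $\Lambda$ and in $k$ points over $o_-$, and nowhere else.
\item For $b \in \Lambda$ the line $T_b S$ projects onto $\ker \psi_b \subset \cN_{B,b}$.
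\item There is an affine neighborhood $U$ of $o_-$, not containing $o_+$, with \'etale coordinates $(x,y,z,t)$, $z = (z_1, \ldots, z_{r-1})$, whose only common zero is $o_-$, in which
$$ I_L = (x,y,z), \qquad I_{\bar S} = (z,t,\phi), \qquad \phi = \sum_{i=0}^k c_i x^i y^{k-i}, \quad c_i \in \cO(U) . $$
The form $\phi_0 = \sum c_i(o_-) x^i y^{k-i}$ has $k$ distinct linear factors.
\end{enumerate}
\end{lemma}

\begin{proof}
Take linear coordinates $(t,x,y,z)$ on an affine chart containing $o_\pm$, so that $o_-$ is the origin and $L$ is the $t$-axis. Let $Q(s)$ be a polynomial with $k + \# \Lambda$ simple roots $s_j$. A germ of curve in $X_1$ transverse to $D$ can be parametrized near $s_j$ as
$$ t = \tau_j(s), \qquad (x,y,z) = Q(s) \zeta_j(s), \qquad \zeta_j(s_j) \neq 0 . $$
For $1 \le j \le k$ take $\tau_j = 0$ and $\zeta_j = (1,j,0,\ldots,0)$. At the remaining roots take germs through the points of $\Lambda$ with tangent lines as in (2). Consider the maps
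$$ \P^1 \to \P^n, \qquad s \mapsto [p_0 : p_1 : Q p_2 : \cdots : Q p_n] $$
of a fixed large degree for which $(p_0, \ldots, p_n)$ has the same $k$-jet at $s_j$ as $(1, \tau_j, \zeta_j)$. These tuples form an affine space. Their values on any subscheme of length two of $\P^1 - \{ s_j \}$ can be prescribed freely. By a dimension count, a general such map sends $\P^1 - \{ s_j \}$ injectively and immersively into $\P^n - L$. Its lift to $X_1$ is then an embedding, and the image $S$ satisfies (1) and (2).

The projection of the germ $(\bar S, o_-)$ to the $(x,y)$-plane is an ordinary $k$-fold point. The local ring of such a point contains every function that vanishes to order $k-1$ on each branch. The functions $z_i$ and $t$ vanish to order $k+1$ on each branch. They are therefore multiples of $x^2$ on $\bar S$, and the Zariski tangent space of $\bar S$ at $o_-$ is the $(x,y)$-plane.

So we may alter $z_i$ and $t$ by terms of second order to make them vanish on $\bar S$. The new $t$ is a local parameter on $L$. After subtracting multiples of $t$, the $z_i$ vanish on $L$ as well. Finally, $\bar S$ is a divisor with an ordinary $k$-fold point in the smooth surface $z = t = 0$. Shrinking $U$ gives (3).
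\end{proof}

\subsection{The first local model}

Let $X_2 = \Bl_S X_1$, with exceptional divisor $F$, and let $B' \cong B$ be the strict transform of $B$. Let $X_+ = \Bl_{B'} X_2$, with exceptional divisor $Y$. We write $D$ and $F$ also for the total transforms, and put
$$ N = - kD - F - Y . $$
The fiber $\Phi$ of $X_+$ over $o_+$ has the irreducible components
$$ Y, \qquad \ti \Pi, \qquad F_b \quad (b \in \Lambda), $$
where $\ti \Pi$ and $F_b$ are the strict transforms of $\Pi$ and of the fiber of $F \to S$ over $b$.

\begin{lemma} \label{plus}
The following hold up to numerical equivalence.
\begin{enumerate}
\item $Y \cong \P(V)$, and $N|_Y = \xi$, $D|_Y = - \delta f$, $F|_Y = (\# \Lambda) f$.
\item On each component of $\Phi$, the class $N$ is represented by a semipositive form whose kernel has dimension at most one at every point.
\item $N + D$ is nef on $\ti \Pi$ and on each $F_b$.
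\item $F_b$ contains a curve $\ell_+$ with $D \cdot \ell_+ = N \cdot \ell_+ = 0$ and $F \cdot \ell_+ = -1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $b \in \Lambda$ take coordinates $(s,w,y_1,\ldots,y_r)$ on $X_1$ in which $B$ is the $s$-axis and $S$ is the $w$-axis. The blow-up is given near $B'$ by $y_i = s y_i'$. Hence $\cN_{B'}$ is the sheaf of sections of $\cN_B$ whose value at each $b \in \Lambda$ lies in the image of $T_b S$, which is $\ker \psi_b$. In suitable local frames $\psi$ is the diagonal matrix with entries $(s,1,\ldots,1)$. So $\psi$ restricts to an isomorphism
$$ \cN_{B'} \cong V(k)(-\Lambda) . $$
It follows that $Y \cong \P(V)$ and $Y|_Y = - \xi + (k \delta - \# \Lambda) f$. Since $D \cdot B' = -\delta$ and $F \cdot B' = \# \Lambda$, we obtain (1), and also (2) for the component $Y$.

The curve $B'$ is transverse to $F$. So $F_b$ is the blow-up of $\P^r$ at a point, and is a $\P^1$-bundle over $\P^{r-1}$. On $F_b$ the class $D$ is trivial, $-F$ is the hyperplane class, and $Y$ is the exceptional divisor. Thus $N$ is the pull-back of the hyperplane class of $\P^{r-1}$. This proves (2) and (3) for $F_b$, and (4) with $\ell_+$ a fiber of the $\P^1$-bundle.

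The component $\ti \Pi$ is the blow-up of $\Pi$ in the product of the ideals $I_\Lambda$ and $I_B$, and $I_B$ pulls back to $\cO(-F-Y)$. Equivalently, $\ti \Pi$ is obtained from $\Bl_B \Pi$ by blowing up the fibers over $\Lambda$, which are smooth of codimension two. The differential of $\ti \Pi \to \Bl_B \Pi$ therefore has kernel of dimension at most one. The sheaf $I_B(\delta)$ is globally generated and $k > \delta$. Hence $N + D$ is the pull-back of a nef class on $\Bl_B \Pi$, and $N$ is the pull-back of an ample class.
\end{proof}

\subsection{The second local model}

Over $o_-$ we use a different small modification, obtained by variation of a torus quotient as in Thaddeus \cite{th}.

\begin{lemma} \label{minus}
There is a normal variety $W$, projective over $U$, and a subvariety $P$ of the fiber over $o_-$, with the following properties.
\begin{enumerate}
\item Over $U - \{ o_- \}$ the variety $W$ is the blow-up of $L \cup \bar S$. The fiber over $o_-$ has dimension at most $n-2$. The closures $D$ and $F$ of the exceptional divisors over $L$ and $\bar S$ are $\Q$-Cartier.
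\item $W - P$ is smooth.
\item There is a morphism $W \to W_0$ of projective $U$-schemes such that $-kD-F$ is the pull-back of a relatively ample $\Q$-divisor, and $W - P$ is the isomorphic inverse image of an open subset of $W_0$.
\item On $P$ the class $kD + F$ is numerically trivial and $D$ is ample. There is a complete curve $\ell_- \subset P$ contained in the smooth locus of $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\C^\times)^2$ act on $\bA^{n+3}$ with the following coordinates and weights, where $\hat z$ stands for $r-1$ coordinates:
$$ \begin{array}{c|c|c|c|c|c}
v & \hat x, \hat y & w & \hat z & \hat t & u \\ \hline
(0,-1) & (1,0) & (k,1) & (1,1) & (0,1) & (-1,0)
\end{array} $$
The equations
$$ x = u \hat x, \qquad y = u \hat y, \qquad z = uv \hat z, \qquad t = v \hat t $$
define an invariant subscheme of $U \times \bA^{n+3}$ that is \'etale over $\bA^{n+3}$. Let $\hat U$ be the hypersurface in this subscheme given by
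\begin{equation} \label{hyp}
vw = \sum_{i=0}^k c_i \hat x^i \hat y^{k-i} .
\end{equation}

A point of $\hat U$ is semistable for a character if the character lies in the cone spanned by the weights of its non-zero coordinates. It is stable if the character lies in the interior of this cone. For characters $(a_0,a_1)$ with $a_1 < a_0 < k a_1$, both conditions define the open set
$$ \hat U^{s} = \{ (\hat x, \hat y, w) \neq 0, \ (\hat z, \hat t) \neq 0 \} \cup \{ uw \neq 0 \} \cup \{ v \hat z \neq 0 \} . $$
Let $W = \hat U^s/(\C^\times)^2$, and let $P$ be the image of the locus $\hat x = \hat y = v = 0$. The invariant monomials are generated by $u \hat x, u \hat y, uv \hat z, v \hat t$ and $u^k vw = \phi$. So the ring of invariants is generated by $\cO(U)$, and $W$ is projective over $U$.

\vskip .1in \noindent {\em Step 1: The fibers.} Where $t \neq 0$ we may normalize $v = 1$. Then $\hat t$ and $w$ are determined by the other coordinates, and stability means $(\hat x, \hat y, \hat z) \neq 0$. The quotient is the blow-up of $L$. Over $U - L$ we may normalize $u = 1$. The equations become $(z,t,\phi) = v (\hat z, \hat t, w)$, and stability means $(\hat z, \hat t, w) \neq 0$. The quotient is the blow-up of $\bar S$. These two open sets cover $U - \{ o_- \}$.

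The fiber of $\hat U^s$ over $o_-$ is contained in the union of the sets
$$ \{ \hat x = \hat y = v = 0 \}, \quad \{ u = v = \phi_0(\hat x, \hat y) = 0 \}, \quad \{ u = \hat t = 0, \ vw = \phi_0(\hat x, \hat y) \} . $$
Each has dimension $n$, so the fiber of $W$ has dimension at most $n - 2$. Hence $D$ and $F$ are the divisors of $u$ and $v$, and the character $(a_0,a_1)$ descends to the $\Q$-line bundle $- a_0 D - a_1 F$. This gives (1).

\vskip .1in \noindent {\em Step 2: Smoothness.} Consider a point of $\hat U^s$ over $o_-$. Suppose first that $(\hat x, \hat y) \neq 0$. Then $u = 0$, so the derivatives of the right-hand side of \eqref{hyp} in $\hat x, \hat y$ are those of $\phi_0$, which do not vanish simultaneously. The stabilizer is trivial, since one of $w, \hat z, \hat t$ is non-zero.

Suppose next that $\hat x = \hat y = 0$. Then $(v,w) \neq 0$ by stability, so \eqref{hyp} is again smooth. If $v \neq 0$, then $w = 0$ and $\hat z \neq 0$, and the stabilizer is trivial. If $v = 0$ the point lies over $P$. Thus $\hat U^s$ is smooth, $W$ is a normal variety, and (2) holds.

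\vskip .1in \noindent {\em Step 3: The wall.} Let $W_0$ be the quotient of $\hat U$ for the character $(k,1)$. At a point of $\hat U^s$ the cone of weights contains $(1,1)$ and $(k,1)$. If the point does not lie over $P$, the cone also contains $(1,0)$ or $(0,-1)$, and so has $(k,1)$ in its interior. The point is then stable for $(k,1)$. This gives (3).

Over $P$ we have $w \neq 0$, so the character $(k,1)$ is trivial there. Normalizing $w = 1$ identifies $P$ with the weighted projective space $\P(1,k-1,\ldots,k-1,k)$, with coordinates $(u,\hat z,\hat t)$, and $D|_P$ with $\cO(1)$. Non-trivial stabilizers occur only where $u = \hat t = 0$ or $u = \hat z = 0$. These loci have codimension at least two in $P$, because $r \ge 2$. A general complete intersection curve $\ell_- \subset P$ avoids them. This gives (4).
\end{proof}

Let $X_- \to W$ be a resolution of singularities obtained by blowing up an ideal supported on the singular locus. Denote by $G$ the exceptional divisor of this blow-up, so that $-G$ is ample over $W$. Denote by $\ti P \subset X_-$ the inverse image of $P$. The curve $\ell_-$ lifts to $X_-$ and is disjoint from $G$.

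\subsection{Gluing}

The varieties $X_+$ and $X_-$ agree over $U - \{ o_- \}$. Glue $X_-$ to the part of $X_+$ over $\P^n - \{ o_- \}$. The result is a smooth variety with a birational morphism
$$ \pi: X \to \P^n $$
that is an isomorphism outside $L \cup \bar S$. Properness is local on the target, so $X$ is complete. The divisors $D$ and $F$ extend to $\Q$-divisors on $X$, by pull-back from $W$. We again write $N = -kD - F - Y$, and $H$ for the pull-back of the hyperplane class.

\begin{proposition} \label{nonproj}
The variety $X$ is not projective.
\end{proposition}

\begin{proof}
The space $\Pic(X) \otimes \Q$ is spanned by $H$ and the exceptional prime divisors of $\pi$. Since $S$ is irreducible, Lemma \ref{minus} (1) shows that it is spanned by $H, D, F, N$ and the components of $G$.

Let $\gamma$ be the curve class $\xi^r$ on $Y$. The classes $\gamma$, $\ell_+$ and $\ell_-$ are orthogonal to $H$, to $N$ and to the components of $G$. By Lemmas \ref{plus} and \ref{minus} their remaining intersection numbers are
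$$ \begin{array}{c|ccc}
 & \gamma & \ell_+ & \ell_-/(D \cdot \ell_-) \\ \hline
D & -\delta & 0 & 1 \\
F & \# \Lambda & -1 & -k
\end{array} $$
Therefore
\begin{equation} \label{relation}
\gamma + (\# \Lambda - k \delta) \, \ell_+ + \frac{\delta}{D \cdot \ell_-} \, \ell_- \equiv 0 .
\end{equation}
The coefficients are positive, by \eqref{count} and Lemma \ref{minus} (4). An ample class would be positive on $\ell_+$ and $\ell_-$, and non-negative on $\gamma$ because $\xi$ is nef. This contradicts \eqref{relation}.
\end{proof}

\section{Boundedness}

In this section we bound the cycles on $X$ and finish the proof of Theorem \ref{main}.

Put $X^\circ = X - (\Phi \cup \ti P)$. Let $X^\flat$ be the variety obtained by using $W_0$ in place of $X_-$ in the gluing. By Lemma \ref{minus} (3), the morphism $X \to X^\flat$ identifies $X^\circ$ with an open subset of $X^\flat$. The class $N$ descends to $X^\flat$, where it is relatively ample over $\P^n - \{ o_+ \}$. In particular $X^\circ$ is quasi-projective.

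By Chow's lemma in the form \cite[Corollary 2.6]{con}, there is a projective variety $\ti X$ with a birational morphism $\nu: \ti X \to X$ that is an isomorphism over $X^\circ$. Fix an ample divisor $\ti A$ on $\ti X$. The schemes $\Phi$ and $\ti P$ are projective, and we fix ample divisors on them as well. The three schemes $\ti X$, $\Phi$, $\ti P$ form a Chow cover of $X$, and degrees refer to this cover.

\begin{lemma} \label{open}
For large $j$ the class $N_1 = N + jH$ is nef on $X$, and
$$ N_1^p \cdot Z \ge c \deg(Z) $$
for every $p$-dimensional subvariety $Z$ that meets $X^\circ$.
\end{lemma}

\begin{proof}
Let $\cF$ be the push-forward of $\cO(- \ti A)$ to $X^\flat$. For a large and divisible integer $a$, the sheaf $\cF(aN)$ is relatively globally generated over $\P^n - \{ o_+ \}$. For large $j$, the push-forward of $\cF(aN + ajH)$ to $\P^n$ is globally generated. It follows that $a \nu^* N_1 - \ti A$ is generated by global sections at every point of $X^\circ$.

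Hence $N_1$ is positive on curves that meet $X^\circ$. It is nef on $\Phi$ by Lemma \ref{plus} (2), and numerically trivial on $\ti P$. So it is nef. On the lift $\ti Z$ of $Z$ we may write $a \nu^* N_1 \sim \ti A + E$ with $E$ effective. Then
$$ a^p N_1^p \cdot Z - \ti A^p \cdot \ti Z = \sum_{i=0}^{p-1} (a \nu^* N_1)^i \cdot \ti A^{p-1-i} \cdot E \ge 0 . \qedhere $$
\end{proof}

Two more classes are needed for the cycles in the special fibers. Since $X_+ \to \P^n$ is a composition of blow-ups, some combination $A$ of $D$, $F$ and $Y$ is ample on $\Phi$. For rational numbers $1 \gg \epsilon \gg \epsilon' > 0$ put
$$ M = N + D + \epsilon A - \epsilon' G . $$
By Lemma \ref{plus} (3) the class $M$ is ample on $\ti \Pi$ and on each $F_b$. By Lemma \ref{minus} (4) it is ample on $\ti P$.

\begin{proposition} \label{bounded}
Every effective $p$-cycle $Z$ of class $\beta$ on $X$ satisfies
$$ \deg(Z) \le C \Vert \beta \Vert^{r/(r-1)} \quad \text{if } p = 1, \qquad \deg(Z) \le C \Vert \beta \Vert \quad \text{if } p \neq 1 . $$
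\end{proposition}

\begin{proof}
The case $p = 0$ is trivial. For $p \ge 1$ we bound the components of $Z$ in three stages. By \eqref{compare}, a fixed cohomology class takes a value at most $C \deg(Z')$ in absolute value on an effective cycle $Z'$. So at each stage the components already treated contribute a controlled error.

\vskip .1in \noindent {\em Step 1: The components that meet $X^\circ$.} Let $Z_1$ be their sum. Since $N_1$ is nef, Lemma \ref{open} gives
$$ c \deg(Z_1) \le N_1^p \cdot Z \le C \Vert \beta \Vert . $$

\vskip .1in \noindent {\em Step 2: The components over $o_+$.} Suppose first that $p \ge 2$, and let $Z_2$ be the part of $Z$ in $\Phi$. On a component of $\Phi$, let $\theta$ be the form of Lemma \ref{plus} (2) and $\alpha$ a K\"ahler form in the class $A$. The form $\theta$ is non-zero on every complex $p$-plane. By compactness $\theta \wedge \alpha^{p-1} \ge c \, \alpha^p$ on all such planes. Hence $N \cdot A^{p-1} \cdot Z_2 \ge c \deg(Z_2)$. Since $N$ is numerically trivial on $\ti P$,
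$$ c \deg(Z_2) \le N \cdot A^{p-1} \cdot (Z - Z_1) \le C \Vert \beta \Vert . $$

Suppose now that $p = 1$, and let $Z_2$ be the part of $Z$ in $Y$. By Lemma \ref{plus} (1),
$$ \cE(Z_2) = N_1 \cdot Z_2 \le N_1 \cdot Z \le C \Vert \beta \Vert . $$
The class $\xi + f$ is ample on $Y$, so Theorem \ref{energy} gives
$$ \deg(Z_2) \le C \big( \cE(Z_2) + d(Z_2) \big) \le C \big( \Vert \beta \Vert + \Vert \beta \Vert^{r/(r-1)} \big) . $$

\vskip .1in \noindent {\em Step 3: The remaining components.} Every component of $Z_3 = Z - Z_1 - Z_2$ lies in $\ti P$, in $\ti \Pi$ or in some $F_b$. The class $M$ is ample on each of these, so
$$ c \deg(Z_3) \le M^p \cdot (Z - Z_1 - Z_2) \le C \big( \Vert \beta \Vert + \deg(Z_1) + \deg(Z_2) \big) . $$
Finally $\Vert \beta \Vert \le C \Vert \beta \Vert^{r/(r-1)}$, because the integral classes form a lattice. Adding the three estimates proves the proposition.
\end{proof}

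\begin{proof}[Proof of Theorem \ref{main} (2)]
Choose a finite morphism $X_0 \to \P^n$, and compose it with a general automorphism of $\P^n$. By Kleiman's transversality theorem \cite{kl:tr} the fiber product
$$ X' = X \times_{\P^n} X_0 $$
is smooth. The projection $h: X' \to X$ is finite and flat, so every component of $X'$ dominates $X$. Hence $X'$ is a complete variety, and $X' \to X_0$ is an isomorphism outside the inverse image of the curve $L \cup \bar S$. The norm under $h$ of an ample line bundle is ample. So $X'$ is not projective, by Proposition \ref{nonproj}.

Pull back the Chow cover of $X$, with its ample divisors, along $h$. The result is a Chow cover of $X'$ for which $\deg(Z) = \deg(h_* Z)$. The bounds of Proposition \ref{bounded} therefore hold on $X'$, and $r/(r-1) = (n-2)/(n-3)$. The bounds on the volume, and so the compactness of the spaces $\cC_\beta(X')$, follow from \eqref{compare}. Properness of the stacks of stable maps follows from Proposition \ref{proper}.
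\end{proof}

\begin{remark} \label{sharp} {\rm (Taming forms and the exponent)}
A closed two-form taming the complex structure is positive on $\cK(X)$. By Lemma \ref{linear}, the varieties of Theorem \ref{main} (2) carry no such form.

The exponent $(n-2)/(n-3)$ is optimal for the variety constructed over $\P^n$. Indeed, the symmetric powers of $V^\vee$ are semistable of degree zero, so $a \xi + 2 g_B f$ is base point free on $Y$ for every $a \ge 1$. The intersection of $r$ general members is a curve of class $a^r \gamma + O(a^{r-1})$. For divisible $a$, add $a^r$ times the other two terms of \eqref{relation}. The resulting cycle has volume at least $c \, a^r$ and class $O(a^{r-1})$.

The exponent tends to $1$ as $n \to \infty$. So the linear bound, which characterizes projectivity by Lemma \ref{linear}, cannot be weakened to $\vol(Z) \le C \Vert [Z] \Vert^{1 + \epsilon}$ for any $\epsilon > 0$ independent of the dimension.
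\end{remark}

\section{Table of notation}

\begin{center}
\begin{tabular}{l|l|l}
Notation & Meaning & Page \\ \hline
$\cK(X)$ & Normalized limits of curve classes & \pageref{linear} \\
$\deg(Z)$ & Degree of a cycle for a Chow cover & \pageref{degree} \\
$Y = \P(V)$ & Flat $\P^r$-bundle over the curve $B$ & \pageref{energysec} \\
$\cE(\Gamma), d(\Gamma)$ & Energy, and degree over $B$ & \pageref{energy} \\
$L, S$ & Centers, with exceptional divisors $D, F$ & \pageref{center} \\
$\Phi$ & Fiber over $o_+$, with components $Y, \ti \Pi, F_b$ & \pageref{plus} \\
$P, \ti P$ & Loci over $o_-$ on which $N$ is trivial & \pageref{minus} \\
$N_1, A, M$ & Classes used to bound cycles & \pageref{open} \\
\end{tabular}
\end{center}

\end{document}
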